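\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\U}{\mathcal U}
\newcommand{\Ob}{\mathcal O}
\newcommand{\eps}{\varepsilon}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{Long-time dynamics of the classical Stefan problem for data of arbitrary size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how solutions of the classical Stefan problem approach their steady states, with no smallness, symmetry or convexity assumption. In the plane, every one-phase solution issuing from a bounded smooth domain has an analytic free boundary for all large times, even if the limit domain is singular. Its temperature is asymptotic to $c\,t^{-a}e^{-\lambda t}\varphi$, where $(\lambda,\varphi)$ is the first Dirichlet eigenpair of the limit domain and $a$ is an explicit sum over the ice grains that vanish at $t=\infty$. In every dimension we give the exact decay law, and show that it is purely exponential outside a set of amplitudes of zero logarithmic capacity. For all bounded weak solutions of the two-phase problem in a container, we prove that the exponential rate is the first eigenvalue of the limiting phases.
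\end{abstract}

\maketitle

\section{Introduction}

\subsection{The problem formulation}
We study the behavior as $t\to\infty$ of a body of water $\Omega(t)\subset\R^d$, $d\ge2$, surrounded by ice at the melting temperature. In the \emph{classical one-phase Stefan problem}, the temperature $p$ and the free boundary $\Gamma(t)=\partial\Omega(t)$ obey
\begin{equation}\label{E:stefan}
\begin{aligned}
p_t-\Delta p&=0&&\text{ in }\Omega(t),\\
p=0,\quad \mathcal V&=-\partial_np&&\text{ on }\Gamma(t),\\
p(0)=p_0,\quad \Omega(0)&=\Omega,
\end{aligned}
\end{equation}
where $n$ is the outward normal and $\mathcal V$ is the normal velocity. Our only assumptions are
\begin{equation}\label{E:data}
\begin{gathered}
\Omega\text{ is bounded, open, connected, and has an interior tangent ball at each boundary point},\\
p_0\in L^\infty(\Omega),\qquad p_0\ge0,\qquad p_0\not\equiv0 .
\end{gathered}
\end{equation}

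Any domain at zero temperature is a steady state. Had\v zi\'c and Shkoller \cite{HS1,HS2} proved that smooth steady states are stable: a small smooth positive temperature produces a global classical solution, which decays with rate $\lambda_1(\Omega)$ up to a small error and converges to a nearby steady state. They singled out the determination of the asymptotic state from the data as a problem of interest. For large data the front collides with itself, ice breaks off and disappears, and the limit domain can be singular. This paper describes the asymptotics in that generality.

\subsection{Notation}
We write $\|\cdot\|_q$ for the $L^q$ norm and $v^\pm=\max(\pm v,0)$. Functions are extended by zero outside their domains. For a bounded open set $U$, the Dirichlet Laplacian is $\Delta_U$, the eigenvalues of $-\Delta_U$ are $\lambda_1(U)\le\lambda_2(U)\le\cdots$, and $G_U=(-\Delta_U)^{-1}$. We set $\lambda_1(\emptyset)=\infty$. The constants $C,c,\theta>0$ may depend on the solution, but not on time. We often use the standard fact
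\begin{equation}\label{E:trunc}
v\in H^1_0(U)\cap C(U),\ \ k\ge0\quad\Longrightarrow\quad (v-k)^+\in H^1_0(\{v>k\}).
\end{equation}

\subsection{Weak solutions and the obstacle problem}\label{S:weak}
Let $\U\subset\R^d$ be a bounded smooth container. The weak form of the two-phase Stefan problem, for the enthalpy $H$, is
\begin{equation}\label{E:weak}
H_t=\Delta p,\quad p=\beta(H):=(H-1)^+-H^-\ \text{ in }\U,\qquad p=0\ \text{ on }\partial\U,\qquad H(0)=H_0\in L^\infty(\U).
\end{equation}
It has a unique bounded solution $H\in C([0,\infty);L^1)$ with $p\in L^2((0,\infty);H^1_0)$, and $p$ is the space-time $L^2$ limit of the solutions of the usual smooth regularizations. The flow preserves order and contracts $L^1$ distances \cite{Fr68,Me,Vi}. The temperature is continuous in $\U$ for $t>0$ \cite{CE}, and $|p|$ is subcaloric.

For $f\in L^\infty(\U)$, let $\Ob[f]\in H^1_0(\U)\cap C^1(\overline\U)$ be the solution $v$ of the obstacle problem
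\[
v\ge0,\qquad \Delta v\le1-f,\qquad \Delta v=1-f\ \text{ in }\{v>0\}.
\]
The map $\Ob$ is monotone and Lipschitz on $L^\infty$. For every open $U\subset\U$, the maximum principle gives
\begin{equation}\label{E:comp}
v\in H^1_0(U),\quad\Delta v\ge1-f\ \text{ in }U\quad\Longrightarrow\quad v\le\Ob[f].
\end{equation}

We recall the link between the two problems \cite{FK}. Let $H_0\ge0$ and $w(t)=\int_0^tp(s)\,ds$, so that $H(t)=H_0+\Delta w(t)$. Comparison with steady states gives $H(t)\ge\min(H(s),1)$ for $t\ge s$. Hence $H=1+p$ in $\{w>0\}$, and \eqref{E:comp} yields
\begin{equation}\label{E:upper}
0\le w(t)\le\Ob[H_0].
\end{equation}
The weak solution of \eqref{E:stefan} is obtained by taking $H_0=(1+p_0)\chi_\Omega$, with $\U$ a ball so large that $\Ob[H_0]$ has compact support. We then set $\Omega(t)=\{w(t)>0\}$ and have
\begin{equation}\label{E:w}
\Delta w-w_t=\chi_{\{w>0\}}-H_0,\qquad w(t)=\Ob[H_0-p(t)].
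\end{equation}
The sets $\Omega(t)$ increase and contain $\Omega$. They are connected, because $w(t)$ is subharmonic outside $\overline\Omega$. By the strong maximum principle, $\Omega(t)=\{p(t)>0\}$ for $t>0$.

\subsection{Steady states and the limit domain}
For $s>0$ define, in a large ball,
\[
w^s=\Ob[(1+sp_0)\chi_\Omega],\qquad D_s=\{w^s>0\},\qquad \ell(s)=\lambda_1(D_s).
\]
The domains $D_s$ are connected and increasing, and $\ell$ is nonincreasing and left continuous. Moreover $\overline\Omega\subset D_s$. Indeed, $w^s$ is positive and superharmonic in $\Omega$, and $\nabla w^s=0$ wherever $w^s=0$, so Hopf's lemma excludes zeros on $\partial\Omega$. We write
\[
w_\infty=w^1,\qquad D=D_1,\qquad\lambda=\lambda_1(D),
\]
and let $\varphi>0$ be the first eigenfunction of $D$, with $\|\varphi\|_2=1$. All these objects are computed from the data by solving stationary problems.

Since $p(t)\to0$ uniformly, \eqref{E:w} shows that $w(t)\uparrow w_\infty$ and $\Omega(t)\uparrow D$. This description of the limit is not new. The domain $D$ is the partial balayage, or mesa, of $H_0$; see \cite{EHKO,GS,BCQ}. Our subject is the way in which it is reached.

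Let $d=2$. We call an isolated point of $\partial D$ a \emph{puncture}. Near a puncture $\Delta w_\infty=1$, so $w_\infty$ is analytic and has an isolated zero. By the splitting lemma there are analytic coordinates $(\xi,\eta)$ in which
\begin{equation}\label{E:order}
w_\infty=\eta^2+\xi^{2k}.
\end{equation}
The integer $k\ge1$ is the \emph{order} of the puncture.

\subsection{Main results}
\begin{theorem}\label{T:main}
Let $d=2$ and assume \eqref{E:data}.
\begin{enumerate}
\item[(a)] There is $T_*<\infty$ such that the solution is classical for $t\ge T_*$, and $\Gamma(t)$ consists of a fixed finite number of disjoint analytic Jordan curves. Moreover $\Gamma(t)\to\partial D$ exponentially fast in the Hausdorff distance.
\item[(b)] The domain $D$ has finitely many punctures $z_1,\dots,z_n$ (possibly none), of orders $k_1,\dots,k_n$. There is $c>0$ such that, in $H^1$,
\begin{equation}\label{E:law}
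p(t)=c\,t^{-a}e^{-\lambda t}\big(\varphi+O(t^{-1/3})\big),\qquad a=\frac{4\pi}{\lambda}\sum_{j=1}^nk_j\,\varphi(z_j)^2 .
\end{equation}
\item[(c)] Every bounded analytic domain with finitely many points removed, with any prescribed orders at these points, is the limit domain of a global classical solution.
\end{enumerate}
\end{theorem}

\begin{remark}
Part (a) holds for all data, including those for which $\partial D$ has cusps, double points or punctures. In those cases a singularity forms at $t=\infty$, but it is never a limit of singularities at times $t_i\to\infty$. Parts (b) and (c) show that the linear rate $e^{-\lambda t}$ can fail. For a disc with a puncture of order $k$ at its center, $a=4k/(j_0J_1(j_0))^2\approx2.57\,k$, where $j_0$ is the first zero of the Bessel function $J_0$.
\end{remark}

In any dimension, the decay is governed by the scalar equation $m'=-\ell(1-m)\,m$. Precisely, define $m(t)$ by
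\begin{equation}\label{E:m}
I(m(t))=t,\qquad I(m)=\int_m^{1/2}\frac{d\delta}{\delta\,\ell(1-\delta)}.
\end{equation}

\begin{theorem}\label{T:alld}
Let $d\ge2$ and assume \eqref{E:data}.
\begin{enumerate}
\item[(a)] There is $c>0$ such that $p(t)=c\,m(t)(\varphi+o(1))$ in $H^1$.
\item[(b)] The limit of $e^{\lambda t}p(t)$ exists, and it is nonzero if and only if
\begin{equation}\label{E:dini}
\int_0^{1/2}\big(\ell(1-\delta)-\ell(1)\big)\frac{d\delta}{\delta}<\infty .
\end{equation}
For the data $(\Omega,sp_0)$, the corresponding limit is nonzero for all $s>0$ outside a set of zero logarithmic capacity.
\item[(c)] If every point of $\partial D$ is regular (see Section \ref{S:known}), the solution is classical for all large $t$. If $d\le4$, this is the case for the data $(\Omega,sp_0)$ for almost every $s>0$.
\end{enumerate}
\end{theorem}

With two phases the front can move in both directions, and there is no obstacle problem for the limit. We define the \emph{limiting phases} $\Omega^\pm_\infty$ as the sets of points having a neighborhood in which $\pm p(t)>0$ for all large $t$. They are open and disjoint.

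\begin{theorem}\label{T:two}
Let $H$ solve \eqref{E:weak}, with $\beta(H_0)\not\equiv0$. Then $\lambda_*=\min\{\lambda_1(\Omega^+_\infty),\lambda_1(\Omega^-_\infty)\}$ is finite, and there is a steady state $H_\infty$ such that
\[
\|p(t)\|_2=e^{-\lambda_*t+o(t)},\qquad\|p(t)\|_2+\|H(t)-H_\infty\|_1\le Ce^{-\lambda_*t}.
\]
The $H^1$ distance from $p(t)/\|p(t)\|_2$ to the first Dirichlet eigenspace of $\Omega^+_\infty\cup\Omega^-_\infty$ tends to zero.
\end{theorem}

\begin{remark}
We do not know whether eventual regularity holds for all data when $d\ge3$. In the two-phase case we do not compute $\Omega^\pm_\infty$ from the data.
\end{remark}

\subsection{Local regularity theories}\label{S:known}
We use the following known results. Let $K$ be a compact set disjoint from $\overline\Omega$. Then $D_x^2w$ is bounded on $K\times[1,\infty)$, and so $|\nabla w|^2\le Cw$ there. The same holds for $w_\infty$; see \cite{Ca77,FRS24}.

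A point of $\Gamma(t)\setminus\overline\Omega$, or of $\partial D$, is \emph{regular} if the complement of $\Omega(t)$, or of $D$, has positive Lebesgue density there. By Caffarelli \cite{Ca77} and Kinderlehrer--Nirenberg \cite{KN77,KN78}, near a regular point $\Gamma(t)$ is an analytic hypersurface depending smoothly on $t$, and $p$ is smooth up to it. Likewise $\partial D$ is analytic near a regular point, and $w_\infty$ is smooth up to it.

In the plane we use Sakai's theorem \cite{Sa91}. Let $0$ be a non-isolated boundary point of an open set $D\subset\C$. Suppose that, near $0$, some function holomorphic in $D$ extends continuously to $\partial D$ with boundary values $\bar z$. Then, near $0$, one of the following holds.
\begin{itemize}
\item \emph{Regular point:} $D$ is one side of a regular analytic arc.
\item \emph{Degenerate point:} the complement of $D$ lies in a regular analytic arc.
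\item \emph{Double point:} $D$ has two components, bounded by two distinct regular analytic arcs tangent at $0$.
\item \emph{Cusp:} $D$ is the image of an upper half-disc, and $\partial D$ is the image of its diameter, under a map that is holomorphic in the whole disc, has a double zero at $0$, and is injective on the closed half-disc.
\end{itemize}

\subsection{Prior work}
The closest results are the small-data theorems of Had\v zi\'c and Shkoller \cite{HS1,HS2} and their two-phase version by Had\v zi\'c, Navarro and Shkoller \cite{HNS}. Those papers also control high Sobolev norms starting from $t=0$, which is impossible for large data. When a source drives the liquid to infinity, the front eventually becomes regular and nearly round \cite{Ma,QV,DMW}. That mechanism is absent here, since the liquid stays bounded.

Much is known about singularities at finite times. Melting rates were studied in \cite{HV,HR,FRT,KW}. Figalli, Ros-Oton and Serra \cite{FRS24} bounded the dimension of the singular set and of the set of singular times, and a recent preprint of Long \cite{Lo} shows that the latter is zero in every dimension. Such local results allow singular times to be unbounded. The last assertion of Theorem \ref{T:alld}(c) rests on the generic regularity theorem of \cite{FRS20}.

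For the Hele-Shaw flow, where complex analysis applies directly, the motion near cusps, double points and degenerate contraction points was studied in \cite{Sa10,LBW,EE}. We borrow from that theory the view of the Schwarz function as a complex curve. The formula for $a$ agrees with the eigenvalue shift $2\pi\varphi(z)^2/|\log\rho|$ caused by a fixed hole of radius $\rho$ at $z$ \cite{Oz}.

\subsection{Methodology}
The first step is to show that $\log\|p(t)\|_2$ is convex, as it is for linear equations \cite{AN}, although the phases move. This makes the normalized temperature compact. To identify its limits when there are two phases, we show that a small amount of cold can only reach liquid points at which the torsion function of the liquid is small.

The second step traps $\Omega(t)$ between two domains $D_s$, with $1-s$ comparable to $\|p(t)\|_2$. This closes a scalar equation for the amplitude.

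The third step is the main one. Near a singular point of $\partial D$ the front has no uniform flatness, so perturbative regularity theory does not apply. In the plane, however, every analytic vector field $X$ of constant divergence gives rise to a function $J=X\cdot\nabla w+O(w)$ that satisfies the heat equation up to an error $O(p)$. We choose for $X$ an anisotropic dilation that preserves the complexified boundary of $D$. Then $J$ vanishes identically at $t=\infty$, and its first-order term is positive. The maximum principle gives $J\ge cp$ for large times, which places a cone of ice at every nearby free boundary point.

Finally, we compute the area of each vanishing ice grain from its logarithmic potential. An exact identity for the first Fourier mode then gives \eqref{E:law}.

\subsection{Plan of the paper}
Section \ref{S:convex} proves Theorem \ref{T:two}. Section \ref{S:law} proves Theorem \ref{T:alld}(a) and (b). Section \ref{S:reg} establishes eventual regularity. Section \ref{S:grains} treats the ice grains and completes the proof of Theorem \ref{T:main}.

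\section{Logarithmic convexity and the exponential rate}\label{S:convex}

In this section $H$ is any solution of \eqref{E:weak} with $\beta(H_0)\not\equiv0$. We set
\[
\eps(t)=\|p(t)\|_2,\qquad\psi(t)=p(t)/\eps(t),\qquad\Lambda(t)=-\frac{d^+}{dt}\log\eps(t).
\]

\subsection{The Dirichlet quotient is bounded}
\begin{lemma}\label{L:convex}
The function $\eps$ is positive and $\log\eps$ is convex. For every $t>0$ we have $\psi(t)\in H^1_0(\U)$ and $\|\nabla\psi(t)\|_2^2\le\Lambda(t)$.
\end{lemma}

\begin{proof}
Let $h$ be smooth and nondecreasing, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[1,\infty)$. Put $b(q)=q+h(q/\delta)$. Let $q=q^\delta$ solve $b(q)_t=\Delta q$ with zero boundary values and uniformly bounded data in $C_c^\infty(\U)$, chosen so that $b(q(0))\to H_0$ in $L^1$ as $\delta\to0$. The function $F(q)=\int_0^qsb'(s)\,ds$ satisfies
\[
0\le F(q)-\tfrac12q^2\le\delta,\qquad b'(q)q^2\le2F(q)+C\delta .
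\]
For $N(t)=\int F(q)$, integration by parts gives
\[
N'=\int b'(q)qq_t=-\int|\nabla q|^2,\qquad N''=2\int b'(q)q_t^2 .
\]
By the Cauchy--Schwarz inequality, $(N')^2\le(N+C\delta)N''$. Thus $\log(N+C\delta)$ is convex.

Along a subsequence, $N\to\eps^2/2$ for almost every $t$. Since $\eps$ is continuous,
\[
\eps((1-\sigma)t_1+\sigma t_2)\le\eps(t_1)^{1-\sigma}\eps(t_2)^\sigma\qquad(t_1,t_2\ge0,\ 0<\sigma<1).
\]
As $\eps(0)>0$, continuity shows that $\eps$ never vanishes. Lower semicontinuity in the identity for $N'$ gives $\|\nabla p\|_2^2\le\Lambda\eps^2$ for almost every $t$. This extends to every $t>0$, because $p$ is continuous in $L^2$ and $\Lambda$ is nonincreasing.
\end{proof}

Hence $\Lambda(t)$ decreases to a limit $\Lambda_\infty\ge\lambda_1(\U)>0$. Since $|p|$ is subcaloric,
\begin{equation}\label{E:sup}
\|p(t)\|_\infty\le C\eps(t-1)\le C\eps(t)\le Ce^{-\Lambda_\infty t}\qquad(t\ge2).
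\end{equation}

\subsection{The reach of a small amount of cold}
\begin{lemma}\label{L:reach}
Let $P\subset\U$ be open, $0<\delta<1$, and $Z=\Ob[(1+\delta)\chi_{\U\setminus P}]$. Then
\[
G_P1\le C\delta^\theta\quad\text{ on }P\cap\overline{\{Z>0\}},
\]
where $C$ and $\theta$ depend only on $\U$.
\end{lemma}

\begin{proof}
Put $u=G_P1$. In $\R^d$ we have
\[
0\le Z\le C\delta,\qquad\Delta Z\ge\chi_{P\cap\{Z>0\}}-\delta,\qquad0\le u\le C,\qquad\Delta u\ge-1 .
\]
Since $u$ is continuous in $P$, it suffices to consider $x\in P$ with $Z(x)>0$. Let $r_j=4^{-j}$, $B^j=B_{r_j}(x)$ and $Z_j=r_j^{-2}\sup_{B^j}Z$. For a constant $\sigma$ to be chosen, call $j$ \emph{thin} if $|B^j\setminus P|\le\sigma|B^j|$, and \emph{thick} otherwise.

For every $j$ we have $Z_{j+1}\le16Z_j$. If $j$ is thin, testing the inequality for $\Delta Z$ with a cutoff gives
\[
|\{Z>0\}\cap B_{r_j/2}(x)|\le C(\sigma+Z_j+\delta)r_j^d .
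\]
The mean value inequality on balls of radius $r_j/4$ then gives
\[
Z_{j+1}\le C_0(\sigma+Z_j+\delta)Z_j+C_0\delta,
\]
with a dimensional constant $C_0\ge d$. Choose $\sigma=1/(6C_0)$ and put $Y_j=\max(Z_j,2C_0\delta)$. Then $Y_0\le C\delta$, and $Y_{j+1}\le Y_j$ whenever $j$ is thin and $Y_j\le\sigma$.

Once $B^j\subset P$, we have $\Delta Z=\chi_{\{Z>0\}}$ in $B^j$. The usual nondegeneracy estimate then gives $Z_j\ge1/(2d)>\sigma$. Consider the first index with $Y_j>\sigma$, and let $n$ be the number of thick indices before it. We obtain $16^nC\delta\ge\sigma$.

Let $u_j=\sup_{B^j}u$. If $j\ge1$ is thick, the mean value inequality on the balls $B_{2r_j}(y)$, $y\in B^j$, gives $u_j\le(1-c)u_{j-1}+C_1r_j^2$ with $c=2^{-d}\sigma$. So the nonincreasing sequence $u_j+C_1r_j^2$ drops by the factor $1-c$ at each thick index $j\ge1$. Therefore $u(x)\le C(1-c)^n\le C\delta^\theta$.
\end{proof}

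\begin{proof}[Proof of Theorem \ref{T:two}]
The function $H(t)-p(t)$ takes values in $[0,1]$, so it is a steady state. The $L^1$ contraction gives $\|H(s)-H(t)\|_1\le2\|p(t)\|_1$ for $s\ge t$. By \eqref{E:sup}, $H(t)$ converges to a steady state at the rate $e^{-\Lambda_\infty t}$.

Let $U\Subset\Omega^\pm_\infty$ be open. For large times $\pm p$ is positive and caloric in $U$, so $\eps(t)\ge ce^{-\lambda_1(U)t}$. Hence $\Lambda_\infty\le\lambda_*$.

Now fix a large $t$. Let $P=\{p(t)>0\}$ and $\delta=\|p(t)\|_\infty$. Take $Z$ as in Lemma \ref{L:reach}, and put $P'=P\setminus\overline{\{Z>0\}}$. Let $\tilde H$ be the solution with datum $(1+\delta)\chi_{\U\setminus P}$. By \eqref{E:upper}, $\tilde H$ vanishes in $P'$ at all times. Since $\beta(1-H)=-\beta(H)$, the function $1-\tilde H$ is also a solution, and comparison gives $H(t+s)\ge1-\tilde H(s)$. Thus $H\ge1$ in $P'$ after time $t$. So $p$ is caloric there and stays positive, which means that $P'\subset\Omega^+_\infty$.

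By \eqref{E:trunc}, $\psi(t)^+\in H^1_0(P)$. For $\tau>0$ let $v=e^{\tau\Delta_P}\psi(t)^+$. The spectral theorem and the Gaussian bound on the heat kernel give
\[
\|v-\psi(t)^+\|_2^2\le\tau\Lambda(t),\qquad\|\nabla v\|_2^2\le\Lambda(t),\qquad\|\Delta_Pv\|_\infty\le C_\tau .
\]
Hence $v\le C_\tau G_P1$, and Lemma \ref{L:reach} gives $v\le C'_\tau\delta^\theta$ on $P\setminus P'$. By \eqref{E:trunc},
\[
(v-C'_\tau\delta^\theta)^+\in H^1_0(\Omega^+_\infty).
\]
Let $\psi_\infty$ be a weak $H^1$ limit of $\psi(t)$ along a sequence $t\to\infty$. Passing to the limit, and then letting $\tau\to0$, we get $\psi_\infty^+\in H^1_0(\Omega^+_\infty)$. By symmetry, $\psi_\infty^-\in H^1_0(\Omega^-_\infty)$. Since $\|\psi_\infty\|_2=1$,
\[
\lambda_*\le\|\nabla\psi_\infty\|_2^2\le\Lambda_\infty\le\lambda_* .
\]
Thus $\Lambda_\infty=\lambda_*$, the limit is a first eigenfunction, and the convergence is strong in $H^1$.
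\end{proof}

\section{Comparison with the stationary family and the decay law}\label{S:law}

From now on we assume \eqref{E:data}. Then $\Omega^+_\infty=D$ and $\Omega^-_\infty=\emptyset$. Let
\[
W(t)=w_\infty-w(t)=\int_t^\infty p(s)\,ds .
\]
Section \ref{S:convex} and dominated convergence give, as $t\to\infty$,
\begin{equation}\label{E:profile}
\Lambda\downarrow\lambda,\qquad\psi\to\varphi\ \text{ and }\ W/\eps\to\varphi/\lambda\ \text{ in }H^1,\qquad0\le p,W\le C\eps .
\end{equation}
Put $\lambda(t)=\lambda_1(\Omega(t))$. By \eqref{E:trunc}, $\lambda\le\lambda(t)\le\Lambda(t)$.

\begin{lemma}\label{L:adiabatic}
We have $\int_1^\infty(\Lambda(t)-\lambda(t))\,dt<\infty$.
\end{lemma}

\begin{proof}
Since $\lambda_2(\Omega(t))\ge\lambda_2(D)>\lambda$, the spectral gap of $\Omega(t)$ is at least some $\gamma>0$ for large $t$. Let $\alpha>0$ be the coefficient of $\psi(t)$ along the first eigenfunction of $\Omega(t)$. Then $1-\alpha^2\le(\Lambda(t)-\lambda(t))/\gamma$. The right side tends to zero, so for large $t$ it also bounds $-\log\alpha$.

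By comparison, $p(t+\tau)\ge e^{\tau\Delta_{\Omega(t)}}p(t)$, and so $\eps(t+\tau)\ge\alpha e^{-\lambda(t)\tau}\eps(t)$. Therefore
\[
\tau\Lambda(t+\tau)\le\int_t^{t+\tau}\Lambda\le\tau\lambda(t)+\frac{\Lambda(t)-\lambda(t)}\gamma .
\]
With $\tau=2/\gamma$ this reads $\Lambda(t)-\lambda(t)\le2(\Lambda(t)-\Lambda(t+\tau))$. The right side is integrable, since $\Lambda$ is bounded and monotone.
\end{proof}

\begin{lemma}\label{L:sandwich}
There are $0<c<1<C$ such that $D_{1-C\eps(t)}\subset\Omega(t)\subset D_{1-c\eps(t)}$ for large $t$.
\end{lemma}

\begin{proof}
Fix $t_1$ with $\overline\Omega\subset\Omega(t_1)$. From $p(t)\ge e^{\Delta_{\Omega(t_1)}}p(t-1)$ and \eqref{E:profile} we get $p(t)\ge c\eps(t)p_0$ for large $t$. The second inclusion follows from \eqref{E:w} and the monotonicity of $\Ob$.

For the first, let $\frac12\le s<1$ and $U=D_s$. Since $w^s=G_U((1+sp_0)\chi_\Omega-1)\ge0$, we have $G_U1\le CG_U\chi_\Omega$. On $\overline\Omega$ we have $G_U\chi_\Omega\le C$ and $G_Up_0\ge G_{D_{1/2}}p_0\ge c$. Both potentials are harmonic in $U\setminus\overline\Omega$, so $G_U\chi_\Omega\le CG_Up_0$ in all of $U$. Hence
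\[
G_Up(t)\le C_1\eps(t)\,G_Up_0,
\]
with $C_1$ independent of $s$. Take $s=1-C_1\eps(t)$ and $v=w^s+(1-s)G_Up_0-G_Up(t)$. Then $v\ge w^s$, and $\Delta v=1-H_0+p(t)$ in $U$. By \eqref{E:comp} and \eqref{E:w}, $w(t)\ge v\ge w^s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:alld}(a), (b)]
By Lemma \ref{L:sandwich},
\[
|\Lambda-\ell(1-\eps)|\le\big(\Lambda-\lambda(t)\big)+\big(\ell(1-C\eps)-\ell(1-c\eps)\big).
\]
The first term is integrable in time by Lemma \ref{L:adiabatic}. For the second, use $\log(1/\eps)$ as the variable; its time derivative is at least $\lambda$. The term becomes the difference of two translates of a bounded monotone function, so it is integrable too.

Since $\frac d{dt}I(\eps)=\Lambda/\ell(1-\eps)$ almost everywhere, $I(\eps(t))-t$ has a finite limit $t_0$. Also $m'/m\to-\lambda$. Hence
\[
\eps(t)=m(t+t_0+o(1))=(e^{-\lambda t_0}+o(1))\,m(t),
\]
which together with \eqref{E:profile} proves (a).

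By \eqref{E:m},
\[
-\log\big(2e^{\lambda t}m(t)\big)=\int_{m(t)}^{1/2}\frac{\ell(1-\delta)-\lambda}{\ell(1-\delta)}\,\frac{d\delta}\delta .
\]
This gives the criterion \eqref{E:dini}. Let $\mu$ be the measure on $(0,\infty)$ with $\mu([r,s))=\ell(r)-\ell(s)$. For the data $(\Omega,sp_0)$, the integral in \eqref{E:dini} equals
\[
\int_{[s/2,s)}\log\frac s{2(s-r)}\,d\mu(r).
\]
It can diverge only where the logarithmic potential of a compactly supported piece of $\mu$ is infinite. Such points form a set of zero logarithmic capacity.
\end{proof}

\section{Approximate symmetries and eventual regularity}\label{S:reg}

For large $t$, the front $\Gamma(t)$ lies in any given neighborhood of $\partial D$. Near $\partial D$ we have $w_t-\Delta w=-\chi_{\{w>0\}}$. We shall show that each point of $\partial D$ has a neighborhood in which $\Gamma(t)$ is regular for all large $t$.

\subsection{A positivity lemma and regular points}
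The following is a parabolic form of an argument of Caffarelli \cite{Ca98}.

\begin{lemma}\label{L:pos}
Let $Q=B_r(x_0)\times(t_0-\tau,t_0]$. Let $f$ be continuous in $Q$, zero on $\{w=0\}$, and smooth with $f_t-\Delta f\ge1$ in $\{w>0\}$. There is $\sigma=\sigma(d,r,\tau)>0$ such that $\|f^-\|_{L^1(Q)}\le\sigma$ implies $f(t_0)\ge0$ in $B_{r/2}(x_0)$.
\end{lemma}

\begin{proof}
The function $f^-$ is subcaloric, so $f^-\le C\sigma$ on $B_{3r/4}(x_0)\times[t_0-\tau/2,t_0]$. For $y\in B_{r/2}(x_0)$, consider
\[
f+\frac{|x-y|^2+t_0-t}{2d+1}.
\]
It is supercaloric in $\{w>0\}$ and nonnegative on $\{w=0\}$. For small $\sigma$ it is nonnegative on the parabolic boundary of $B_{r/4}(y)\times(t_0-\tau/2,t_0]$. Hence it is nonnegative at $(y,t_0)$.
\end{proof}

Let $y\in\Gamma(t_0)\setminus\overline\Omega$. Apply the lemma around $(y,t_0)$ to $f=Mp-\partial_ew-w$, with $|e|=1$. Since $p>0$ in $\{w>0\}$, we have $\|f^-\|_{L^1}\to0$ as $M\to\infty$, uniformly in $e$. This recovers the known bound \cite{Ca78}
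\begin{equation}\label{E:lip}
|\nabla w(t_0)|\le Mp(t_0)\quad\text{ near }y,
\end{equation}
where $M$ may depend on $(y,t_0)$.

\begin{lemma}\label{L:regular}
If $x_0\in\partial D$ is regular, then it has a neighborhood in which $\Gamma(t)$ is regular for all large $t$.
\end{lemma}

\begin{proof}
Let $\nu$ be the inner normal at $x_0$. As $x\to x_0$ in $D$, we have $\nabla w_\infty=(\nu+o(1))\dist(x,\partial D)$ and $w_\infty=O(\dist(x,\partial D)^2)$. So $\partial_ew_\infty\ge w_\infty$ in some ball $B_r(x_0)$, for all unit vectors $e$ with $e\cdot\nu\ge\frac12$. The function $f=\partial_ew-w$ satisfies $f^-\le|\nabla W|$ there. By Lemma \ref{L:pos}, for large $t$ we have $\partial_ew(t)\ge0$ in $B_{r/2}(x_0)$ for all such $e$. Each point of $\Gamma(t)$ in this ball is therefore the vertex of a cone of ice.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:alld}(c)]
The first assertion follows from Lemma \ref{L:regular} and compactness. For $s'>s$, \eqref{E:comp} gives
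\[
w^{s'}-w^s\ge(s'-s)\,G_{D_s}p_0,
\]
and $G_{D_s}p_0$ is positive in $D_s$. Theorem 1.1 of \cite{FRS20} applies to continuous increasing families of solutions of $\Delta v=\chi_{\{v>0\}}$ in a ball that grow at least linearly in the parameter on compact subsets of their positivity sets. It states that, for $d\le4$, almost every member has only regular free boundary points. We apply it in countably many balls covering the complement of $\overline\Omega$.
\end{proof}

\subsection{The singular points of a planar limit domain}
From now on $d=2$. We write $z=x_1+ix_2$ and $\partial=\frac12(\partial_1-i\partial_2)$. Vectors are identified with complex numbers, so that $V\cdot\nabla v=\re(2V\partial v)$ for real $v$. A real-analytic function is extended holomorphically to the variables $(z,\zeta)\in\C^2$, the real plane being $\{\zeta=\bar z\}$. Put
\[
S[v]=\bar z-4\partial v,\qquad S=S[w_\infty].
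\]
Near $\partial D$, the function $S$ is holomorphic in $D$ and equals $\bar z$ on $\partial D$. So Sakai's theorem applies.

There are no degenerate points. Near such a point $\Delta w_\infty=1$ almost everywhere, so $w_\infty$ is analytic and vanishes on the whole arc. The degenerate points thus form a one-dimensional manifold, which is compact by the description of the other cases. If it were nonempty, it would contain a Jordan curve with points of $D$ on both sides, although $D$ is connected. By compactness, $\partial D$ is therefore regular except for finitely many punctures, double points and cusps.

Near a non-isolated boundary point, taken to be $0$, the set $D$ is covered by one or two \emph{charts}. A chart is a map $T$, holomorphic near $0$ with $T(0)=0$, that sends an upper half-disc injectively into $D$ and its diameter into $\partial D$. Let $T^*(s)=\overline{T(\bar s)}$. The functions $S\circ T$ and $T^*$ agree on the diameter, so
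\begin{equation}\label{E:chart}
S\circ T=T^*.
\end{equation}
The function $\varphi\circ T$ solves $\Delta u+\lambda|T'|^2u=0$ and vanishes continuously on the diameter. By boundary regularity and Hopf's lemma,
\begin{equation}\label{E:hopf}
\varphi(T(s))=h(s)\im s,\qquad h\text{ smooth and positive up to the diameter}.
\end{equation}

\begin{lemma}\label{L:field}
Let $0$ be a puncture, a double point or a cusp. There is a real-analytic vector field $X$ near $0$, with constant divergence $2\kappa$, whose complexification $X^z\partial_z+X^\zeta\partial_\zeta$ has the following properties in $D$ near $0$:
\begin{gather}
X^\zeta(z,S)=X^z(z,S)\,S',\label{E:tangent}\\
2\kappa\varphi-V\cdot\nabla\varphi\ge\tfrac12\varphi,\qquad\text{where }V(z)=X^z(z,S(z)).\label{E:sign}
\end{gather}
\end{lemma}

\begin{proof}
\emph{Step 1: an equation for the graph of $S$.} We claim that there are real-analytic coordinates $(\xi,\eta)$ centered at $0$ and an integer $N\ge2$ such that
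\[
\Psi=\eta^2\pm\xi^N\quad\text{ satisfies }\quad\Psi(z,S(z))=0\ \text{ in $D$ near }0 .
\]
It suffices to find $\Psi=\eta^2+f(\xi)$ with $f=O(\xi^2)$ and $f\not\equiv0$, and then to change $\xi$.

At a puncture take $\Psi=|\nabla w_\infty|^2=\frac14|\bar z-S(z)|^2$. Its complexification has the factor $\zeta-S(z)$. Its Hessian at $0$ is $2(D^2w_\infty(0))^2\ne0$, so the splitting lemma gives the required form. Here $f\not\equiv0$, since otherwise $w_\infty$ would vanish along a curve.

At a double point, write the two arcs as $x_2=g_\pm(x_1)$ after a rotation, and take $\Psi=(x_2-g_+)(x_2-g_-)$. Then $f=-\frac14(g_+-g_-)^2$.

At a cusp, after a rotation and a change of parameter, the boundary is $x_1=\sigma^2$, $x_2=g_0(\sigma^2)+\sigma g_1(\sigma^2)$. Here $g_1(0)=0$, and $g_1\not\equiv0$ by injectivity. Take $\Psi=(x_2-g_0(x_1))^2-x_1g_1(x_1)^2$.

In the last two cases let $\gamma=(T,T^*)$ for a chart $T$. Then $\Psi\circ\gamma$ vanishes for real $s$, and hence identically. The claim follows from \eqref{E:chart}.

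\emph{Step 2: the vector field.} Let $E=\xi\partial_\xi+\frac N2\eta\partial_\eta$ and $2\kappa=1+\frac N2\ge2$. Write the Euclidean area element as $\rho\,d\xi\,d\eta$, and define
\[
X=gE,\qquad g=\frac{2\kappa}{\rho}\int_0^1\sigma^{2\kappa-1}\rho(\sigma\xi,\sigma^{N/2}\eta)\,d\sigma .
\]
Then $g$ is analytic, $g(0)=1$, and $E(g\rho)+2\kappa g\rho=2\kappa\rho$. The last identity says that $\operatorname{div}X=2\kappa$.

We have $X\Psi=Ng\Psi$, and $d\Psi\ne0$ in a punctured neighborhood of $0\in\C^2$. On the graph of $S$, both $(X^z,X^\zeta)$ and $(1,S')$ lie in the kernel of $d\Psi$. This proves \eqref{E:tangent}.

\emph{Step 3: the sign.} Since $2\kappa\ge2$, it suffices to show that $\limsup_{z\to0}V\cdot\nabla\varphi/\varphi\le1$. A puncture has zero capacity, so $\varphi$ is smooth and positive across it. Since $V(0)=0$, the limit there is zero.

In a chart, tangency gives $X(\gamma(s))=\omega(s)\gamma'(s)$ for small $s\ne0$. Applying both sides to $\xi$, we find
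\[
\omega=\frac{(g\xi)\circ\gamma}{(\xi\circ\gamma)'}.
\]
The function $\xi\circ\gamma$ vanishes at $0$ to a finite order $q\ge1$; otherwise $\Psi\circ\gamma=0$ would force $\gamma\equiv0$. So $\omega$ is holomorphic, real on the real axis, and $\omega(s)=s/q+O(s^2)$. Since $V\circ T=\omega T'$, \eqref{E:hopf} gives
\[
\frac{V\cdot\nabla\varphi}{\varphi}\circ T=\frac{\im\omega}{\im s}+\frac{\omega\cdot\nabla h}{h}\longrightarrow\frac1q\le1\qquad\text{as }s\to0.\qedhere
\]
\end{proof}

\subsection{A nearly caloric derivative along $X$}
The field $X-\kappa x$ is divergence free. It therefore equals $(-\partial_2\Phi,\partial_1\Phi)$ for a real-valued analytic function $\Phi$, that is,
\[
X^z=2i\Phi_\zeta+\kappa z,\qquad X^\zeta=-2i\Phi_z+\kappa\zeta .
\]
Define
\[
J[v]=\im\Phi(z,S[v])+\kappa(x\cdot\nabla v-2v).
\]
Since $0\notin D$, we have $\nabla w(t,0)=0$, and so $|S[w(t)]|\le C|z|$ for $t\ge1$. Hence $J[w(t)]$ and $J[w_\infty]$ are defined and continuous in a fixed disc $B_r$. We take $r$ so small that Lemma \ref{L:field} holds there.

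\begin{lemma}\label{L:J}
In $B_r$ and for $t\ge1$, the function $J=J[w]$ satisfies:
\begin{enumerate}
\item[(a)] $|J-X\cdot\nabla w|\le Cw$; in particular $J=0$ on $\{w=0\}$;
\item[(b)] $|J_t-\Delta J|\le C_1p$ in $\{w>0\}$;
\item[(c)] $J(t)/\eps(t)\to\lambda^{-1}(2\kappa\varphi-V\cdot\nabla\varphi)$ in $L^1(B_r)$ as $t\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Since $\Phi(z,\bar z)$ is real, Taylor's formula gives
\[
\im\Phi(z,\bar z-4\partial w)=\big(2i\Phi_\zeta(z,\bar z)\big)\cdot\nabla w+O(|\nabla w|^2).
\]
Now use $|\nabla w|^2\le Cw$.

(b) In $\{w>0\}$ we have $\bar\partial S[w]=1-\Delta w=-p$ and $\partial_tS[w]=-4\partial p$. For $F=\Phi(z,S[w])$ this gives
\[
F_t=-4\Phi_\zeta\,\partial p,\qquad\Delta F=4\partial\bar\partial F=-4\partial(\Phi_\zeta\,p).
\]
The terms containing $\partial p$ cancel, and
\[
F_t-\Delta F=4p\,\big(\Phi_{z\zeta}+\Phi_{\zeta\zeta}\,\partial S[w]\big).
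\]
This is $O(p)$, because $D_x^2w$ is bounded. Also $(\partial_t-\Delta)(x\cdot\nabla w-2w)=-2p$.

(c) In $D\cap B_r$ we have $4\partial(x\cdot\nabla w_\infty-2w_\infty)=S-zS'$. By \eqref{E:tangent},
\[
4\partial J[w_\infty]=-2i(\Phi_z+\Phi_\zeta S')+\kappa(S-zS')=X^\zeta-X^zS'=0 .
\]
So $J[w_\infty]$ is locally constant in $D\cap B_r$. It is continuous and vanishes on the nonempty set $B_r\setminus D$. Hence $J[w_\infty]\equiv0$. Since $S[w]=S+4\partial W$, expansion around $w_\infty$ gives
\[
J=2\kappa W-V\cdot\nabla W+O(|\nabla W|^2).
\]
We conclude by \eqref{E:profile}.
\end{proof}

\begin{proposition}\label{P:singular}
Every puncture, double point or cusp of $D$ has a neighborhood in which $\Gamma(t)$ is regular for all large $t$.
\end{proposition}

\begin{proof}
We have $w_\infty\le C_2\varphi$ in $D$. Indeed, this holds on $\overline\Omega$, and in $D\setminus\overline\Omega$ the function $w_\infty$ is subharmonic while $\varphi$ is superharmonic.

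Let $c_0=1/(8\lambda)$ and $\tau=c_0/C_1$. For large $t_0$, define on $Q=B_r\times(t_0-\tau,t_0]$
\[
\tilde J=J-c_0p+C_1(t-t_0)p,\qquad f=\frac{4\lambda C_2}{\eps(t_0)}\tilde J-w .
\]
By Lemma \ref{L:J}(a) and (b), $f=0$ on $\{w=0\}$ and $f_t-\Delta f\ge1$ in $\{w>0\}$. In $Q$ we have $\tilde J\ge J-2c_0p$ and $1\le\eps(t)/\eps(t_0)\le C$. By Lemma \ref{L:J}(c) and \eqref{E:sign}, the quotient $(J-2c_0p)/\eps$ converges in $L^1(B_r)$ to a function that is at least $\varphi/(4\lambda)$. Since $w\le C_2\varphi$, it follows that $\|f^-\|_{L^1(Q)}\to0$ as $t_0\to\infty$. Lemma \ref{L:pos} gives
\[
J(t_0)\ge c_0\,p(t_0)\quad\text{ in }B_{r/2}
\]
for all large $t_0$.

Fix such a time and a point $y\in\Gamma(t_0)\cap B_{r/2}$. By Lemma \ref{L:J}(a) and \eqref{E:lip}, near $y$ we have
\[
X\cdot\nabla w+Cw\ge2\delta|\nabla w|,\qquad\delta=c_0/(2M).
\]
Since $X$ is continuous, in a smaller neighborhood
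\[
e\cdot\nabla w\ge-Cw\quad\text{ for every vector $e$ with }|e-X(y)|<\delta .
\]
As $w(t_0,y)=0$, Gronwall's inequality gives $w(t_0,y-\sigma e)=0$ for all these $e$ and all $\sigma\in[0,\sigma_0]$, with some $\sigma_0>0$. These points contain a truncated open cone with vertex $y$, also when $X(y)=0$. Hence $y$ is regular.
\end{proof}

\section{The last ice grains and the proof of the main theorem}\label{S:grains}

Let $K(t)=D\setminus\Omega(t)$ be the ice that has yet to melt. By \eqref{E:w} and \eqref{E:profile},
\begin{equation}\label{E:W}
\Delta W=\chi_K-p\ \text{ in }\R^2,\qquad|K|=\int p\le C\eps,\qquad w_\infty=W\le C\eps\ \text{ on }K .
\end{equation}
For large $t$, the set $K$ splits into a part $K_j$ near each puncture $z_j$ and a part $K_0$ near the rest of $\partial D$. By \eqref{E:order},
\begin{equation}\label{E:size}
|y-z_j|\le C\eps^{1/(2k_j)}\quad\text{ for }y\in K_j .
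\end{equation}
In a chart, \eqref{E:chart} gives $4\partial(w_\infty\circ T)=(\overline T-T^*)T'$. So $w_\infty\circ T$ extends analytically across the diameter. It is positive for $\im s>0$, and the \L ojasiewicz inequality gives $\im s\le C(w_\infty\circ T)^\theta$ on a smaller closed half-disc. With \eqref{E:hopf} and a finite covering, we get
\begin{equation}\label{E:K0}
\varphi+\dist(\cdot,\partial D)\le C\eps^\theta\quad\text{ on }K_0 .
\end{equation}
We take $\theta\le1/(2k_j)$ for all $j$. Set
\[
L=\log(1/\eps),\qquad R=(\Lambda-\lambda)^{1/2}+\frac{\log L}L .
\]
Then $L/t\to\lambda$ and $R\to0$. Since $\psi\in H^1_0(D)$ is nonnegative and $\|\nabla\psi\|_2^2\le\Lambda$, the spectral gap of $D$ gives
\begin{equation}\label{E:gap}
\|\psi-\varphi\|_{H^1}\le CR .
\end{equation}

\begin{proposition}\label{P:area}
For $1\le j\le n$,
\[
|K_j(t)|=\frac{4\pi k_j\varphi(z_j)}\lambda\,\frac\eps L\,\big(1+O(R)\big).
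\]
\end{proposition}

\begin{proof}
Points have zero capacity, so the Green function $G$ of $D$ is that of $D\cup\{z_1,\dots,z_n\}$. By \eqref{E:W}, $W=G_Dp-G_D\chi_K$ at every point of the latter domain.

Let $|x-z_j|\le C\eps^{1/(2k_j)}$. Since $G(x,\cdot)$ is bounded in $L^2$, \eqref{E:gap} gives $G_Dp(x)=\eps\varphi(z_j)/\lambda+O(\eps R)$. For $y\in K_0$, the maximum principle gives $G(x,y)\le C\varphi(y)$. So $K_0$ contributes $O(\eps^{1+\theta})$ by \eqref{E:K0}. On the grains $K_i$ with $i\ne j$, $i\ge1$, the function $G(x,\cdot)$ is bounded. With $\Sigma=\sum_{i\ge1}|K_i|$, we obtain
\begin{equation}\label{E:green}
W(x)=\frac{\eps\varphi(z_j)}\lambda-\frac1{2\pi}\int_{K_j}\log\frac1{|x-y|}\,dy+O(\Sigma+\eps R).
\end{equation}

For the upper bound take $x=z_j$, where $W=0$. By \eqref{E:size},
\[
\frac{L|K_j|}{4\pi k_j}\le\frac{\eps\varphi(z_j)}\lambda+O(\Sigma+\eps R).
\]
Summing over $j$ gives $\Sigma\le C\eps/L$. Hence the errors here and in \eqref{E:green} are $O(\eps R)$.

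For the lower bound, use the coordinates \eqref{E:order} and average \eqref{E:green} in $\xi$ over the arc
\[
\eta=0,\qquad|\xi|\le\rho:=(\eps/L)^{1/(2k_j)}.
\]
On this arc $W\le w_\infty\le\eps/L$. Since $|x-y|\ge c|\xi(x)-\xi(y)|$, the average of $\log(1/|x-y|)$ is at most $\log(1/\rho)+C$, uniformly in $y\in K_j$. Therefore
\[
\frac{(L+\log L)|K_j|}{4\pi k_j}\ge\frac{\eps\varphi(z_j)}\lambda-C\eps R .\qedhere
\]
\end{proof}

The next lemma produces data with a given limit. It applies, for example, to an analytic horseshoe whose two ends touch.

\begin{lemma}\label{L:realize}
Let $D'$ be a bounded domain. Let $v\in C^{1,1}(\R^2)$ be smooth and positive in $D'$ and zero elsewhere, with $\Delta v=1$ in $\{0<v<\delta_0\}$ for some $\delta_0>0$. Then there are data satisfying \eqref{E:data} for which $D=D'$ and $w_\infty=v$ near $\partial D$.
\end{lemma}

\begin{proof}
Let $\delta<\delta_0$ be a small positive regular value of $v$, and let $\Omega=\{v>\delta\}$. By the maximum principle, each component of $\Omega$ meets $\{v\ge\delta_0\}$. That set lies in a compact connected subset of $D'$. So $\Omega$ is connected when $\delta$ is small.

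Choose $0<\sigma<\delta_0-\delta$ such that $|\nabla v|^2\ge\sigma$ on $\{\delta\le v\le\delta+\sigma\}$. Define $\Theta(s)=s$ for $s\le\delta$, and $\Theta'(s)=(1-(s-\delta)/\sigma)^+$ for $s\ge\delta$. Put $p_0=-\Delta\Theta(v)$ in $\Omega$. This function equals $|\nabla v|^2/\sigma-\Theta'(v)>0$ on $\{\delta<v<\delta+\sigma\}$, and vanishes in the rest of $\Omega$. Then $\Delta\Theta(v)=\chi_{D'}-(1+p_0)\chi_\Omega$, so $w_\infty=\Theta(v)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
(a) Cover $\partial D$ by finitely many of the neighborhoods given by Lemma \ref{L:regular} and Proposition \ref{P:singular}. There is then a time $T_*$ after which every point of $\Gamma(t)$ is regular. By Section \ref{S:known}, the solution is classical for $t\ge T_*$, and $\Gamma(t)$ is a smooth family of compact embedded analytic curves. In particular the number of its components is constant.

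By \eqref{E:size} and \eqref{E:K0}, $\Gamma(t)$ lies within distance $C\eps^\theta$ of $\partial D$. Conversely, let $x\in\partial D$. Nondegeneracy gives $\sup_{B_\rho(x)}w_\infty\ge\rho^2/4$, while $W\le C\eps$. So a disc of radius $C\sqrt\eps$ centered at $x$ meets $\Omega(t)$, and hence $\Gamma(t)$. Since $\eps\le Ce^{-\lambda t}$, the convergence is exponential.

(b) Let $A(t)=\int W\varphi$, so that $A'=-\int p\varphi$. Testing \eqref{E:W} with $\varphi$ gives the exact identity
\begin{equation}\label{E:ode}
A'=-\lambda A-\int_K\varphi .
\end{equation}
By Proposition \ref{P:area}, \eqref{E:size} and \eqref{E:K0},
\[
\int_K\varphi=\sum_{j=1}^n\varphi(z_j)|K_j|+O(\eps^{1+\theta})=\big(a+O(R)\big)\frac\eps L .
\]
From \eqref{E:ode} and \eqref{E:gap} we get $\lambda A=\eps(1+O(R))$. Therefore
\begin{equation}\label{E:ode2}
-\frac{A'}A=\lambda+\frac{\lambda\,(a+O(R))}L .
\end{equation}
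The last term is $O(1/t)$, so a first integration gives $L=\lambda t+O(\log t)$. Since $\Lambda$ is nonincreasing,
\[
(t-1)(\Lambda(t)-\lambda)\le\int_1^t(\Lambda-\lambda)=O(\log t).
\]
Thus $R=O(t^{-1/3})$, and \eqref{E:ode2} becomes $-A'/A=\lambda+a/t+O(t^{-4/3})$. A second integration gives
\[
\eps(t)=c\,t^{-a}e^{-\lambda t}\big(1+O(t^{-1/3})\big)
\]
with $c>0$. Together with \eqref{E:gap}, this is \eqref{E:law}.

(c) We construct $v$ as in Lemma \ref{L:realize}. Along the analytic boundary curves, solve $\Delta v=1$ with zero Cauchy data by the Cauchy--Kovalevskaya theorem. The solution is positive in an inner collar. Near $z_j$ take
\[
v=\tfrac14|z-z_j|^2\quad\text{if }k_j=1,\qquad v=\tfrac12\big(\im(z-z_j)\big)^2+\re\,(z-z_j)^{2k_j}\quad\text{if }k_j\ge2 .
\]
These functions have Laplacian $1$, are positive in a punctured neighborhood of $z_j$, and have the form \eqref{E:order} with $k=k_j$. Extend $v$ to a smooth positive function on the rest of the domain, and apply Lemma \ref{L:realize}.

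Finally, restart the resulting solution at time $T_*$. By (a), the restarted solution is classical for all time. Its limit potential is $W(T_*)$, which is positive exactly in $D$. Each $z_j$ is an interior point of the ice at time $T_*$, since the front of a classical solution advances with positive speed. So $W(T_*)=w_\infty$ near $z_j$, and the orders are unchanged.
\end{proof}

\end{document}
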